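# On the sums of nonlinear regular Cantor sets

Claude

*Autonomous unpublished manuscript*

**Abstract.** Moreira and Yoccoz proved that two regular Cantor sets whose dimensions add up to more than 1 acquire stable intersections after a small perturbation. We prove that no perturbation is needed if the sets are of class $C^4$, neither is essentially affine, and they are not both essentially projective. Every such pair satisfies the criterion of the recurrent compact set. Under the same nonlinearity conditions, the arithmetic sum is the closure of its interior when the dimensions add up to more than 1, and has Lebesgue measure zero otherwise.

## 1 Introduction

Much of the theory of homoclinic bifurcations depends on knowing when two regular Cantor sets intersect robustly. Newhouse [N] showed that thick ones do. Palis conjectured that, typically, the difference set $K-K'$ either has measure zero or contains an interval (see [PT]). After a first step in [PY], Moreira and Yoccoz [MY] proved this: among pairs whose dimensions add up to more than 1, an open and dense set has stable intersections. Moreira and Silva [MS] carried the method to horseshoes in dimension at least three. There it gives blenders, and intervals in the images of stable Cantor sets by $C^1$ functions.

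The tool of [MY] and [MS] is a compact set of configurations which is recurrent under renormalization. It is found for a random perturbation of the system, so these theorems say nothing about a system given in advance. Sannami's example [S] shows that Palis's alternative does have exceptions. For a given nonlinear pair, the dimension of the sum was determined by Moreira [Mo] (see also [HS]). Recently Algom, Rodriguez Hertz and Wang [ARW] proved the absolute continuity of the corresponding convolutions, so the sum has positive measure when the dimensions add up to more than 1.

In this work we obtain intervals and stable intersections for **every** pair of $C^4$ regular Cantor sets with dimension sum larger than 1 which satisfies two explicit conditions: neither set is **essentially affine**, and at least one is not **essentially projective** (Theorem 4.3). The conditions are open and dense, so for $C^\infty$ Cantor sets this contains the theorem of [MY]. They can also be checked on examples. They hold, for instance, for any two Julia sets of maps $x^2+c$ with $c<-2$.

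We keep the criterion of the recurrent compact set and a Marstrand-like argument, which goes back to Kaufman [K]. We replace the probabilistic argument by a proof that the renormalizations of any single curve spread out in the space of configurations. This draws on four ideas from elsewhere.

- The nonlinearity of a long inverse branch essentially determines the branch. We prove this by the strategy of Hochman [Ho] and Bárány, Hochman and Rapaport [BHR]. Separation properties of these nonlinearities are also studied in [BKT].
- The local entropy averages of Hochman and Shmerkin [HS] give a subsystem with uniform estimates.
- Bourgain's projection theorem [B, He] increases dimension, as in [BFLM]. Our increment step is a version of the multislicing argument of Bénard and He [BH].
- A counting argument of Golod–Shafarevich type (compare [Mi]) produces the recurrent set.

We do not treat pairs with an essentially affine member, or pairs of two essentially projective sets. The Cantor sets of surface horseshoes are in general only $C^{1+\alpha}$, and are not covered either.

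Section 2 fixes the notations and Section 3 studies the nonlinearities. Section 4 states the Main Theorem and proves its consequences. Sections 5 to 8 prove the Main Theorem.

## 2 Context and notations

A **regular Cantor set** of class $C^4$ is the maximal invariant set $K$ of a mixing, eventually expanding $C^4$ Markov map $\psi$ on finitely many disjoint compact intervals. Its Hausdorff dimension $d$ lies in $(0,1)$. Two such sets have **stable intersection** if, for every $\alpha\in(0,1)$, they still intersect after all sufficiently $C^{1+\alpha}$-small perturbations of their defining maps.

Let $D_1f=f''/f'$, and let $D_2f=(D_1f)'-\frac12(D_1f)^2$ be the Schwarzian derivative. For $m=1,2$,
$$D_m(f\circ h)=D_mh+(h')^m\,(D_mf)\circ h.\tag{2.1}$$
A **past** $\theta$ of $x\in K$ is a backward orbit of $x$. Apply $D_m$ to the inverse branch of $\psi^n$ along $\theta$. By (2.1), the result converges in $C^1$ to a function $D_m^\theta$, which depends continuously on $\theta$. These are the nonlinearities of the limit geometries of [MY].

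**Definition 2.1.** $K$ is **essentially affine** if $D_1^\theta(x)$ does not depend on $\theta$, for every $x\in K$. It is **essentially projective** if the same holds for $D_2^\theta(x)$.

Both properties are invariant under $C^4$ changes of coordinates. The first implies the second, since $K$ is perfect. Failure to be essentially projective is an open condition. It is also dense: change $\psi'''$ at one point of a homoclinic orbit.

**Example 2.2.** Let $\psi(x)=x^2+c$ with $c<-2$, and let $q=D_2^\theta$ for the past which always uses the branch $\sqrt{x-c}$. Then $q$ is analytic on $(c,\infty)$, and $q(x)\ge\frac38(x-c)^{-2}$. If $K$ were essentially projective, (2.1) would give $q(x)=q(-x)$ on $K$, hence on $(c,-c)$. This is impossible as $x\to c$.

We call $K$ **reduced** if it is generated by increasing inverse branches $f_1,\dots,f_l$ which map an interval $I\subset[-1,1]$ onto disjoint subintervals of its interior, and $f_1(x)=\lambda x$. We extend $f_1$ linearly to $\mathbb R$.

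**Lemma 2.3.** *Every open set meeting $K$ contains a subset of $K$ which is reduced in some $C^4$ chart, is generated by inverse branches of an iterate of $\psi$, and has dimension arbitrarily close to $d$. If $K$ is not essentially affine, or not essentially projective, the same can be required of the subset.*

*Proof.* Let $I$ be a slight enlargement of a small cylinder. For $n$ large and even, take all increasing inverse branches of $\psi^n$ which send this cylinder into itself, and linearize one of them. It is standard that the dimension of their attractor tends to $d$.

The set of $x\in K$ where $D_m^\theta(x)$ depends on $\theta$ is open and forward invariant. If it is not empty, it is therefore all of $K$. By compactness, every $x$ then has two backward orbits of bounded length whose extensions always give different values. For $n$ large, both extend to generators. ∎

From now on $K$ and $K'$ are reduced, except in Theorem 4.3. The generators of $K'$ are $h_j:I'\to I'$, with $h_1(y)=\lambda'y$, and its dimension is $d'$. We put
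$$\sigma=d+d',\qquad \gamma=\sigma-1 .$$

For a word $a$, let $f_a=f_{a_1}\circ\dots\circ f_{a_n}$ and $r_a=|f_a(I)|/|I|$. Let $\Sigma(r)$ be the set of minimal words with $r_a\le r$. We use the following consequences of bounded distortion.

- We have $f_a'\asymp r_a$, and $f_a^{(i)}=O(r_a)$ for $i\le4$.
- We have $\#\Sigma(r)\asymp r^{-d}$.
- An interval of length $R\ge r$ meets $O((R/r)^d)$ cylinders of size $\asymp r$.

For a pair of words $p=(a,b)$, one for each Cantor set, put $z_p=(x_p,y_p)=(f_a(0),h_b(0))$. The pair is **long** if both words end with so many letters 1 that $f_a$ and $h_b$ are defined on $[-20,20]$ and send it into $I$ and $I'$.

**Lemma 2.4 (Steering).** *Suppose $K$ is not essentially affine. Given $C,\varepsilon>0$ and $i$, there are finitely many pairs $(a,b)$, with all words beginning and ending with $1^i$, for which the numbers $\log(f_a'(0)/h_b'(0))$ are $\varepsilon$-dense in $[-C,C]$.*

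*Proof.* If all the numbers $\log f_a'(0)$ lay in a discrete group, each $f_j'$ would be locally constant on $K$. Then $f_j''$ would vanish on $K$, which is excluded. So finite sums of these numbers are dense modulo $\log\lambda$. Concatenating words with long strings of letters 1 between them realizes these sums with arbitrarily small error. Take $b=1^j$ with $j$ large, and adjust the number of final letters 1 in $a$. ∎

## 3 The dimension of the nonlinearities

In this section either $m=1$ and $K$ is not essentially affine, or $m=2$ and $K$ is not essentially projective. We write $D=D_m$. Pasts are left-infinite words, and
$$D^{\theta a}=Df_a+(f_a')^m\,D^\theta\circ f_a.\tag{3.1}$$

Let $\phi>0$ be the Lipschitz function such that $\sum_i(f_i')^d\,\phi\circ f_i=\phi$. Let $P_x$ be the law under which $\theta$ ends with $a$ with probability $f_a'(x)^d\phi(f_ax)/\phi(x)$. Given $\theta=\theta'a$, the law of $\theta'$ is $P_{f_ax}$. Also $dP_x/dP_y=1+O(|x-y|)$.

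Let $\nu_x$ be the law of $D^\theta(x)$ under $P_x$. We write $\mathcal D_n$ for the partition into dyadic cubes of side $2^{-n}$, and $[Y]_n$ for the cube containing $Y$. Entropies are in base 2.

**Proposition 3.1.** *Uniformly in $x\in K$, we have $H(\nu_x,\mathcal D_n)=(d/m+o(1))\,n$.*

**Lemma 3.2.** *For every $y\in K$, the points $(D^\theta(y),(D^\theta)'(y))$ are not collinear.*

*Proof.* Let $V(y)$ be the span of their differences. By (3.1), $V(y)$ contains the image of $V(f_iy)$ under the invertible map
$$(q,q')\mapsto (f_i'(y))^m\,\big(q,\ m\,D_1f_i(y)\,q+f_i'(y)\,q'\big).$$
The points $f_a(y)$ are dense in $K$. By semicontinuity, $\dim V(y)$ is constant, and by our hypothesis $V(y)$ always contains a vector with $q\neq0$.

If the dimension is 1, then $V(y)$ is spanned by $(1,c(y))$, where $c$ is continuous and $c=mD_1f_i+f_i'\cdot c\circ f_i$. Iterating gives $c=mD_1^\theta$ on $K$ for every $\theta$. So $K$ is essentially affine, a contradiction. ∎

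The next lemma takes the place of Hochman's inverse theorem.

**Lemma 3.3.** *Let $X,\tilde X$ be bounded random variables with $2^{-i}\le\tilde X-X\le C2^{-i}$. Suppose the laws of $[X]_i$ and $[\tilde X]_i$ differ by at most $\varepsilon$ in $\ell^1$. Then*
$$H([X]_i\mid[X]_{i-k})\ge-\log\big((C+1)2^{-k}+\varepsilon\big).$$

*Proof.* Let $u_j$ and $\tilde u_j$ be the masses of the $j$-th interval of $\mathcal D_i$, and put $G_j=\mathbb P(X<(j+1)2^{-i}\le\tilde X)$. Then $u_j\le G_j$, $\sum G_j\le C+1$ and $G_j-G_{j-1}=u_j-\tilde u_j$. In each $J\in\mathcal D_{i-k}$, every $u_j$ is therefore at most
$$M_J=2^{-k}\sum_{J}G_j+\sum_{J}|u_j-\tilde u_j|.$$
The conditional entropy is at least $\sum_Ju(J)\log(u(J)/M_J)\ge-\log\sum_JM_J$. ∎

*Proof of Proposition 3.1.* The support of $\nu_x$ meets $O(2^{nd/m})$ intervals of $\mathcal D_n$, which gives the upper bound.

Let $E_k=\inf_xH(\nu_x,\mathcal D_k)$. By (3.1), $\nu_x$ is an average of affine copies of measures $\nu_y$ with ratios $\asymp2^{-i}$. By concavity,
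$$H(\nu_x,\mathcal D_{i+k}\mid\mathcal D_i)\ge E_k-O(1).\tag{3.2}$$
So $E_k/k$ has a limit $e$. Suppose that $\kappa=d-me>0$. In particular, $e<1$.

Let $n\to\infty$, put $r=2^{-n}$, and choose $x$ with $H(\nu_x,\mathcal D_{(m+1)n})=(m+1)en+o(n)$. Write $\theta=\theta'a$, where $a$ is the shortest final word with $r_a\le r$. Put
$$Y=\big(r^{-m}Df_a(x),\ r^{-m}f_a'(x)^m,\ f_a(x)\big),\qquad X=r^{-m}D^\theta(x)=Y_1+Y_2D^{\theta'}(Y_3).$$
By (3.2), $H([X]_0)=men+o(n)$ and $H([X]_n\mid[X]_0)=en+o(n)$. Up to $O(1)$ choices, $[X]_0$ and $[Y]_0$ determine each other, and $[Y]_n$ determines $a$. Hence
$$H([Y]_n\mid[Y]_0)=\kappa n+o(n).\tag{3.3}$$

By Lemma 3.2 and compactness, there are $c>0$ and $l_0$ with the following property. For every $y\in K$ and every unit vector $v\in\mathbb R^3$, there is a word $w$ of length $l_0$ such that $v_1+v_2D^\theta(y)+v_3(D^\theta)'(y)$ has constant sign and modulus at least $c$ on the pasts ending with $w$.

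Let $W$ be the last $l_0$ letters of $\theta'$. Given $Y$ and $W$, the law of $X$ is a copy of some $\nu_y$ with ratio $\asymp1$. It follows that $H([X]_n\mid Y,W)=en+o(n)$, and that the mutual information satisfies
$$I\big(([X]_n,W);Y\mid[Y]_0\big)=o(n).\tag{3.4}$$

Fix a large $k$, and choose $i$ uniformly between $\sqrt n$ and $n-\sqrt n$. Let $e_i(Y,W)$ be the entropy of the conditional law of $X$ for $\mathcal D_i$ given $\mathcal D_{i-k}$. Then
$$e_i(Y,W)\ge E_k-O(1),\qquad \mathbb E\,e_i(Y,W)\le ek+o(1).$$
We claim that $e_i(Y,W)\ge k-C$ with probability at least $c'$, where $C$ and $c'>0$ do not depend on $k$. Since $e<1$, this is a contradiction for large $k$.

Let $Y',Y''$ be copies of $Y$, conditionally independent given a common $[Y]_i$. Let $\pi$ be the probability that $|Y'-Y''|\ge2^{-i-k_0}$. The average of $H([Y]_{i+k_0}\mid[Y]_i)$ is at most $O(1)+3k_0\pi$. By (3.3), we can fix $k_0$ so that $\pi\ge\kappa/4$.

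Next fix $k_1\gg k_0$. Apply the chain rule and Pinsker's inequality to (3.4). With probability $1-o(1)$, the laws of $([X]_n,W)$ given $Y\in[Y']_{i+k_1}$ and given $Y\in[Y'']_{i+k_1}$ are $o(1)$-close in total variation.

Suppose both events occur. Choose $w$ for the point $Y_3'$ and the direction of
$$(Y_1''-Y_1',\ Y_2''-Y_2',\ Y_2'(Y_3''-Y_3')).$$
Condition both laws on $W=w$, an event whose probability is bounded below. Changing the laws by $o(1)$, we may couple them by using the same $\theta'$ in both. The two values of $X$ then differ by a quantity of constant sign and of size $\asymp2^{-i}$.

By Lemma 3.3, one of the two laws has entropy $k-O(1)$ for $\mathcal D_i$ given $\mathcal D_{i-k}$. Replacing $Y$ by $Y'$ moves $X$ by $O(2^{-i})$, so $e_i(Y',w)\ge k-O(1)$. This proves the claim. ∎

**Corollary 3.4.** *Fix $C_0>1$ and $\eta>0$. Let $\mathcal S_r$ be the set of words with $r/C_0\le r_a\le C_0r$. As $r\to0$, uniformly in $x\in K$, all but $o(r^{-d})$ words $a\in\mathcal S_r$ satisfy*
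$$\#\{\tilde a\in\mathcal S_r:|Df_{\tilde a}(x)-Df_a(x)|\le R^m\}\le r^{-\eta}(R/r)^d\quad\text{for all }R\ge r.\tag{3.5}$$

*Proof.* The left side is at most $Cr^{-d}\nu_x(B(Df_a(x),CR^m))$. The measure $\nu_x$ lives on $O(R^{-d})$ intervals of length $R^m$, and has almost maximal entropy on them. So any $O(R^{-d+\eta/2})$ of these intervals have total mass $o(1)$. Apply this to the intervals of mass at least $R^{d-\eta/2}$ and their neighbours, for the finitely many scales $R=r^{j\eta/4}\ge r$ with $j\ge1$. ∎

## 4 The criterion of the recurrent compact set and its consequences

### 4.1 Recurrent compact sets

Let $g:[-1,1]\to\mathbb R$ be continuous and let $p=(a,b)$ be long. The **renormalization** of $g$ by $p$ is
$$g_p=h_b^{-1}\circ g\circ f_a:[-1,1]\to[-20,20],$$
when this is defined. Distances between functions are uniform distances. Given a finite set $\mathcal W$ of long pairs, a **renormalized line** is a function $\ell_p$, where $\ell$ is an increasing affine map and $p$ is a concatenation of elements of $\mathcal W$.

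**Definition 4.1.** A compact set $\mathcal K\subset C([-1,1],[-10,10])$ containing an increasing affine map is **recurrent** if there are $\mathcal W$ and $\varepsilon_0>0$ with the following property. For every $g\in\mathcal K$ there is $p\in\mathcal W$ such that $\mathcal K$ contains $g_p$ and all renormalized lines within $\varepsilon_0$ of $g_p$.

### 4.2 Main theorem

**Theorem 4.2 (Main Theorem).** *Let $K$ and $K'$ be reduced, with $d+d'>1$. If $K$ is not essentially projective and $K'$ is not essentially affine, there is a recurrent compact set.*

**Theorem 4.3.** *Let $K$ and $K'$ be any regular Cantor sets of class $C^4$. Suppose that neither is essentially affine and that at least one is not essentially projective. Let $F$ be a $C^1$ function near $K\times K'$ whose two partial derivatives do not vanish.*

*(i) If $d+d'>1$, then $F(K\times K')$ is the closure of its interior. Moreover, for every $u\ne0$, the set of $t$ such that $K$ and $uK'+t$ have stable intersection is dense in $K-uK'$.*

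*(ii) If $d+d'\le1$, then $F(K\times K')$ has Lebesgue measure zero.*

In particular, every set $K+uK'$ either has measure zero or contains an interval. For horseshoes whose stable Cantor sets are such products, (i) gives intervals in their $C^1$ images, as in [MS], without perturbing the horseshoe.

### 4.3 Proof of the consequences

**Lemma 4.4.** *Let $\mathcal K$ be recurrent and let $\ell\in\mathcal K$ be increasing and affine. Suppose that $\varphi$ is $C^1$-close to $\ell$, and that the generators of $\tilde K,\tilde K'$ are $C^{1+\alpha}$-close to those of $K,K'$. Then $\varphi(\tilde K)\cap\tilde K'\neq\emptyset$.*

*Proof.* Extend $\tilde f_1$ and $\tilde h_1$ to $\mathbb R$, keeping them close to $f_1$ and $h_1$. Write $f_a=A_a\circ k_a$, where $A_a$ is affine and tangent to $f_a$ at $0$. Use the same notation for $K'$ and for the perturbed maps. By bounded distortion, $\tilde k_a$ is $C^1$-close to $k_a$, uniformly in $a$.

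The perturbed renormalization is
$$\tilde\varphi_p=\tilde k_b^{-1}\circ(\tilde A_b^{-1}\varphi\tilde A_a)\circ\tilde k_a,$$
and the logarithm of the derivative of the middle factor has small oscillation. Fix $\varepsilon_1\ll\varepsilon_0$. For small enough perturbations, every $\tilde\varphi_p$ bounded by 11 is therefore within $\varepsilon_1$ of a renormalized line.

Suppose $\tilde\varphi_p$ is within $\varepsilon_1$ of $g\in\mathcal K$, and choose $q\in\mathcal W$ for $g$. Then $\tilde\varphi_{pq}$ is within $\varepsilon_0/2$ of $g_q$. So the renormalized line near $\tilde\varphi_{pq}$ belongs to $\mathcal K$, and we can continue forever. The graph of $\varphi$ thus comes arbitrarily close to the compact set $\tilde K\times\tilde K'$. ∎

*Proof of Theorem 4.3.* We may assume that $K$ is not essentially projective.

(i) In any neighbourhood of a point of $K\times K'$, Lemma 2.3 gives a reduced pair to which Theorem 4.2 applies. Reversing one chart if necessary, we may assume that the level curves of $F$ are increasing.

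Renormalize them by $(1^i,1^j)$, with $\lambda^i\asymp\lambda'^j$ small, followed by a pair from Lemma 2.4. They become $C^1$-close to the lines parallel to $\ell$. Lemma 4.4 then applies to an open interval of levels. For $F=x-uy$, it also gives stability.

(ii) For $d+d'<1$ this follows by comparing dimensions. Let $d+d'=1$, so that the length measure $\mathcal H^1$ on $K\times K'$ is Ahlfors regular. Take charts as in Lemma 2.3, and put $K_0=K\cap I$ and $K_0'=K'\cap I'$. Their product has two null projections. By Besicovitch's theorem [Ma, Chapter 18], both sets $K_0'\pm uK_0$ are null for some $u>0$.

Fix $\varepsilon>0$. By Lemma 2.4, every small ball of radius $R$ centred in $K\times K'$ contains a copy $\Pi$ of $K_0\times K_0'$ of size at least $c(\varepsilon)R$ on which $F$, rescaled, is as close to $y\pm ux$ as we wish. So we can arrange $|F(\Pi)|\le\varepsilon\mathcal H^1(\Pi)$.

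Finitely many disjoint such sets cover a fixed proportion of any relatively open subset. By exhaustion, countably many disjoint ones cover almost all of $K\times K'$. Hence $|F(K\times K')|=O(\varepsilon)$. ∎

## 5 Sketch of the proof of the Main Theorem

We first select about $\rho^{-\sigma}$ long pairs of size about $\rho$, called blocks. No curve with slope near a certain number $s$ meets many more than $\rho^{-\gamma}$ of them. Moreover, the 2-jet of a renormalized curve determines the last block up to about $\rho^{-\gamma}$ choices, and its 3-jet essentially determines that block.

The Marstrand-like argument gives a set $X$ of curves. Outside a bad subset of polynomially small measure, each curve of $X$ has the expected number of renormalizations inside $X$.

We then follow the renormalizations of a single curve. The estimate for 3-jets prevents them from clustering, so they fill a set of positive dimension. The estimate for 2-jets shows that this dimension cannot decrease, and Bourgain's theorem makes it increase until it is almost full. So few of the renormalizations are bad, and a counting argument gives the recurrent set.

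## 6 Preparation for the Marstrand-like and counting arguments

We assume from now on the hypotheses of Theorem 4.2. All objects depend on a scale $\rho$, which tends to zero along a sequence. We write $A\lessapprox B$ for $A\le\rho^{-o(1)}B$. The numbers of blocks in words are fixed as $\rho\to0$, and estimates are uniform in all other data.

For $p=(a,b)$ and a triple $\zeta=(x,y,u)$, put
$$\Delta_m(p,\zeta)=D_mf_a(x)-u^mD_mh_b(y),\qquad p\cdot\zeta=\big(f_a(x),\,h_b(y),\,u\,h_b'(y)/f_a'(x)\big).$$
By (2.1),
$$\Delta_m(p'p,\zeta)=\Delta_m(p,\zeta)+f_a'(x)^m\,\Delta_m(p',p\cdot\zeta).\tag{6.1}$$
For $\zeta=(x,g_p(x),g_p'(x))$, the same rule gives
$$D_mg_p(x)=\Delta_m(p,\zeta)+f_a'(x)^m\,D_mg(f_ax).\tag{6.2}$$

**Proposition 6.1 (Blocks).** *There is a sequence $\rho\to0$ of powers of $1/2$ for which the following objects exist: a number $s\in[1,2]$, a number $\beta\to0$ with $\beta\gtrapprox1$, and a set $\mathcal P=\mathcal P^+\sqcup\mathcal P^-$ of long pairs such that:*

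*(a) For $(a,b)\in\mathcal P^\pm$ and $x,y\in[-20,20]$, both $f_a'(x)$ and $h_b'(y)$ lie in $[\rho^{1+o(1)},\rho]$, and*
$$\beta\le\pm\log\big(f_a'(x)/h_b'(y)\big)\le2\beta.$$
*Also $f_a^{(i)}=O(\beta^2f_a')$ and $h_b^{(i)}=O(\beta^2h_b')$ for $i=2,3,4$.*

*(b) $\#\mathcal P^\pm\gtrapprox\rho^{-\sigma}$, and the rectangles $f_a(I)\times h_b(I')$ are disjoint.*

*(c) If $|\log(g'/s)|\le2\sqrt\beta$ and $Y$ is an interval with $|Y|\ge\rho^k$, then*
$$\#\{p\in\mathcal P^k:\ x_p\in Y,\ |y_p-g(x_p)|\le\rho^k\}\lessapprox(|Y|/\rho^k)^\gamma.$$

*(d) Let $\zeta=(x,y,u)$ with $|x|,|y|\le20$ and $|\log(u/s)|\le2\sqrt\beta$, and let $t_1,t_2\in\mathbb R$. There are $\lessapprox\rho^{-\gamma k}$ words $p\in\mathcal P^k$ with $|\Delta_1(p,\zeta)-t_1|\le\rho^k$. Only $\lessapprox1$ of them also satisfy $|\Delta_2(p,\zeta)-t_2|\le\rho^{2k}$.*

By subdivision, (c) and (d) remain true when the tolerances are multiplied by $\rho^{-o(1)}$.

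*Proof.* It suffices to treat $k=1$ with $3\sqrt\beta$ in place of $2\sqrt\beta$. Indeed, each block changes slopes by $O(\beta)$. So (c) follows by removing the first block repeatedly, and (d) follows by removing the last one, using (6.1).

Let $r$ be a small power of $1/2$. Put $\beta=r^4$ and $\rho=r^n$, where $n$ is very large in terms of $r$. Let $\mathcal S=\mathcal S_r\times\mathcal S_r'$, with $C_0$ large.

Call the elements $p$ of $\Sigma(r^n)\times\Sigma'(r^n)$ **cores**. The prefixes $p_k\in\Sigma(r^k)\times\Sigma'(r^k)$ of a core satisfy $p_k=p_{k-1}q_k$ with $q_k\in\mathcal S$. For $s\in[1,2]$, define $\zeta_k=(x_k,y_k,s_k)$ by $p_k\cdot\zeta_k=(x_p,y_p,s)$. Then $(x_k,y_k)\in K\times K'$, and $s_k/s\asymp1$ does not depend on $s$.

*Local estimates.* Fix a large constant $C_1$. Define three functions of $(p,s)$.

- $F_k$ counts the $q\in\mathcal S$ such that $z_{p_{k-1}q}$ is within $C_1r^k$ of the line of slope $s$ through $z_p$.
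- $B_k$ counts the $q\in\mathcal S$ with $|\Delta_1(q,\zeta_k)-\Delta_1(q_k,\zeta_k)|\le C_1r$.
- $B_k'$ counts those of the latter which also satisfy $|\Delta_2(q,\zeta_k)-\Delta_2(q_k,\zeta_k)|\le C_1r^2$.

For real $A$ and $A'$, the set of $s$ with $|A-s_k^mA'|\le\varepsilon$ has measure $O(\varepsilon/\max(|A|,|A'|,\varepsilon))$. Summing over dyadic $R$ between $r$ and $O(1)$, we obtain
$$\int_1^2F_k\,ds\le C\sum_R\frac rR\Big(\frac Rr\Big)^\sigma=O(r^{-\gamma}).$$

Fix $\eta>0$. Call $(p,k)$ good if the two words of $q_k$ satisfy (3.5) at $x_k$ and $y_k$, for each $m$ to which Corollary 3.4 applies. The point $(x_k,y_k)$ depends only on the part of $p$ after $q_k$. So, uniformly in $k$ and $n$, a proportion $1-o(1)$ of the cores is good as $r\to0$.

For good $(p,k)$, the same summation gives $\int B_k\,ds\le r^{-\gamma-3\eta}$. If $K'$ is not essentially projective, then, since $\sigma<2$,
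$$\int_1^2B_k'\,ds\le Cr^{-2\eta}\sum_R\frac{r^2}{R^2}\Big(\frac Rr\Big)^\sigma\le r^{-3\eta}.$$
If $K'$ is essentially projective, the numbers $D_2h_b(y_k)$, $b\in\mathcal S'_r$, agree up to $O(r^2)$. The condition on $\Delta_2$ then leaves $O(r^{-\eta})$ choices for the first word of $q$. For each of them, the condition on $\Delta_1$ leaves on average $Cr^{-\eta}\sum_R(r/R)(R/r)^{d'}$ choices for the second word. Again $\int B_k'\,ds\le r^{-3\eta}$.

All three functions are $O(r^{-\sigma})$. Use Jensen's inequality, and let $\eta\to0$ slowly as $r\to0$. We find $s$ such that at least half of the cores satisfy
$$\prod_{k=1}^n\max(1,r^\gamma F_k)\,\max(1,r^\gamma B_k)\,B_k'\lessapprox1.\tag{6.3}$$

*The blocks.* Divide these cores into two halves, one for each sign. Apply Lemma 2.4 with $\varepsilon,\lambda^i,\lambda'^i\le\beta^2$. Append to each core a steering pair which brings $\log(f_a'/h_b')$ within $O(\beta^2)$ of $\pm\frac32\beta$. The steering pairs depend only on $r$. So (a) and (b) hold if $n$ is large enough.

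For the rest we use an elementary fact. If the product of the numbers of children along every branch of a finite tree is at most $Z$, then the tree has at most $Z$ leaves.

For (c), we may assume $r^{j+1}<|Y|\le r^j$. There are $O(1)$ possible prefixes $p_j$. Arrange the relevant cores in a tree by their prefixes. The slope of $g$ is $s+O(r^2)$, so $p_{k-1}$ has at most $F_k(p,s)$ children, for every leaf $p$ below it. By (6.3), there are $\lessapprox r^{-\gamma(n-j)}$ leaves.

For (d), fix the steering pair $e$. By (6.1), at the cost of a factor $\lessapprox1$, we may prescribe $\Delta_m(p,e\cdot\zeta)$ up to $\rho^m$ for the core $p$. Arrange the relevant cores in a tree by choosing $q_n,q_{n-1},\dots,q_1$ in this order.

Once $q_{k+1},\dots,q_n$ are chosen, the triple $\zeta'=q_{k+1}\cdots q_ne\cdot\zeta$ is known, and (6.1) prescribes $\Delta_m(q_k,\zeta')$ up to $O(r^m)$. For every leaf $p$ below this vertex, $\zeta'$ is within $O(r^2)$ of $\zeta_k$. This follows from (a), because $e$ begins with $(1^i,1^i)$. The functions $\Delta_m(q,\cdot)$ are uniformly Lipschitz. So the vertex has at most $B_k(p,s)$ children, or at most $B_k'(p,s)$ if both conditions are imposed. Now apply (6.3). ∎

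Let $U$ be the set of functions $g$ on $[-1,1]$ such that
$$|g(0)|\le6,\qquad|\log(g'(0)/s)|\le\sqrt\beta,\qquad|g''|,\ |g'''|,\ \mathrm{Lip}(g''')\le\beta.$$
It is compact. Suppose that $g\in U$, $p\in\mathcal P^k$ and $|g_p(0)|\le6$. By (a), the last three quantities are $O(\beta^2)$ for $g_p$, and the intermediate renormalizations have modulus at most 4 at $0$. The bound $O(\beta^2)$ also holds for lines renormalized by arbitrarily many blocks, as long as the resulting slope is bounded.

A **path** from $g\in U$ is a word in the blocks along which all renormalizations of $g$ lie in $U$. By (c), there are $\lessapprox\rho^{-\gamma k}$ paths of length $k$ from $g$.

## 7 Marstrand-like argument

Fix a smooth probability density $\vartheta$ on $[-1,1]$ which is positive on $[-\frac12,\frac12]$. For a measure $\nu$ in the plane, put
$$\Pi_\varepsilon\nu(t,u)=\varepsilon^{-1}\int\vartheta\big((y-ux-t)/\varepsilon\big)\,d\nu(x,y).$$

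**Lemma 7.1.** *Let $\nu$ be a probability measure on $[-2,2]^2$ with $\nu(B(z,R))\le AR^\sigma$ for all $z$ and $R$. For $\varepsilon'\le\varepsilon$,*
$$\int_{-3}^3\int_{\mathbb R}|\Pi_\varepsilon\nu-\Pi_{\varepsilon'}\nu|^2\,dt\,du=O(A\varepsilon^{\gamma/2}).$$

*Proof.* We have $|\hat\vartheta(\varepsilon\xi)-\hat\vartheta(\varepsilon'\xi)|^2\le C|\varepsilon\xi|^{\gamma/2}$. By Plancherel's theorem and the substitution $\eta=(-u\xi,\xi)$, the integral is at most
$$C\varepsilon^{\gamma/2}\int|\hat\nu(\eta)|^2|\eta|^{\gamma/2-1}d\eta.$$
The last integral is a multiple of the $(1+\gamma/2)$-energy of $\nu$, which is $O(A)$. ∎

Let $M=\lceil18/\gamma\rceil$. Fix an integer $m\ge1$, to be chosen in Section 8.4, and put
$$n=Mm,\qquad\mathcal W^\pm=(\mathcal P^+)^m(\mathcal P^\pm)^{n-m},\qquad\mathcal W=\mathcal W^+\cup\mathcal W^-.$$
Let $Z_j(g)$ be the number of $p\in(\mathcal P^+)^m$ with $|y_p-g(x_p)|\le j\rho^m$, and let $E=\rho^m(\#\mathcal P^+)^m$. Define the compact sets
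$$X=\{g\in U:\ |g(0)|\le5,\ |\log(g'(0)/s)|\le3n\beta,\ Z_2(g)\ge E/100\},$$
$$X_0=\{g\in U:\ |g(0)|\le4,\ |\log(g'(0)/s)|\le(3n-1)\beta,\ Z_1(g)\ge E/100\}.$$

The $\rho^m$-neighbourhood of $X_0$ in $U$ lies in $X$. Choose a continuous function $\chi:U\to[0,1]$ which vanishes outside $X$ and equals 1 within $\rho^m/2$ of $X_0$. Define an operator on $C(U)$ by
$$T\Phi(g)=\sum_{p\in\mathcal W,\ g_p\in U}\chi(g_p)\,\Phi(g_p).$$
For $g\in X$, every non-zero term comes from a path.

For a word $q=(a,b)$ in the blocks, possibly empty, the lines renormalized by $q$ are
$$g^{t,u}=k_b^{-1}(t+u\,k_a),$$
with $k_a,k_b$ as in Lemma 4.4. Here $k_a'$ and $k_b'$ are $1+O(\beta^2)$.

**Proposition 7.2.** *The set of $(t,u)$ with $t+ux\in X_0$ has measure $\gtrapprox1$. Moreover, there is $\Lambda\gtrapprox\rho^{-\gamma n}$ such that the **bad set***
$$\mathcal B=\{g\in X:\ T1(g)<\Lambda\}$$
*has the following property. For every $q$, the set of $(t,u)$ such that $g^{t,u}$ is within $\rho^{n+2m}$ of $\mathcal B$ has measure $\lessapprox\rho^{\gamma m/2}$.*

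*Proof.* Consider renormalizations $g$ of a family of parallel lines, with slopes as required in $X_0$. Parametrize them by $t'=g(0)\in[-4,4]$. Their graphs sweep a neighbourhood of $[-1,1]^2$ with speed $1+o(1)$, so $\int Z_1\,dt'\ge E$. Also $Z_1\lessapprox E$ by (b) and (c). Hence
$$|\{t':g\in X_0\}|\gtrapprox1.\tag{7.1}$$
Since $\beta\gtrapprox1$, this proves the first assertion.

Fix $q$. Only values of $u$ with $|\log(u/s)|\le(3n+1)\beta$ matter. Divide this range into intervals $C$ of length $\rho^{2m}$, with centres $u_C$. Attach to $C$ the family $\mathcal W_C=\mathcal W^-$ if $u_C\ge s$, and $\mathcal W_C=\mathcal W^+$ otherwise. By (a), renormalization of $g^{t,u_C}$ by $\mathcal W_C$ gives slopes as required in $X_0$.

For $p=(a',b')\in\mathcal W_C$, let
$$Y_p=\{(x,g^{t,u_C}(x)):\ x\in f_{a'}([-1,1]),\ (g^{t,u_C})_p\in X_0\}.$$
This set lies within $O(\rho^n)$ of $z_p$. By (7.1), its area is $\gtrapprox\rho^{2n}$.

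Work in the coordinates $(k_a(x),k_b(y))$, in which the curves $g^{t,u}$ are lines. Let $\nu_C$ be the average over $p\in\mathcal W_C$ of normalized area on $Y_p$. By (b), it satisfies the hypothesis of Lemma 7.1 with $A\lessapprox1$. For each sign, fix one of the measures $\nu_C$ and call it $\nu^\pm$.

Put $\varepsilon_1=C_2\rho^m$ with $C_2$ large, $\varepsilon_2=\rho^{n/3}$ and $\varepsilon_3=\rho^{2n}$. If $g^{t,u}$ is within $\rho^{n+2m}$ of $X$, then $Z_3(g^{t,u})\ge E/100$. Therefore $\Pi_{\varepsilon_1}\nu^\pm(t,u)\ge4c$ for a constant $c>0$. We now make three comparisons, in which $u\in C$ and the sign is that of $C$.

- By Lemma 7.1, $|\Pi_{\varepsilon_1}\nu^\pm-\Pi_{\varepsilon_2}\nu^\pm|\le c$ outside a set of measure $\lessapprox\rho^{\gamma m/2}$.
- The measure $\nu_C$ is obtained from $\nu^\pm$ by moving mass by $O(\rho^n)$. So $|\Pi_{\varepsilon_2}\nu^\pm-\Pi_{\varepsilon_2}\nu_C|=O(\rho^{n/3})$.
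- By Lemma 7.1, $|\Pi_{\varepsilon_2}\nu_C-\Pi_{\varepsilon_3}\nu_C|\le c$ for all $C$, outside a set of measure $\lessapprox\rho^{-2m+\gamma n/6}\le\rho^m$.

Outside these exceptional sets, $\Pi_{\varepsilon_3}\nu_C(t,u)\ge c$. Each $p$ contributes $\lessapprox\rho^{\sigma n-n}$ to this quantity. So the graph of $g^{t,u}$ passes within $O(\rho^{2n})$ of at least $\Lambda$ sets $Y_p$, for some $\Lambda\gtrapprox\rho^{-\gamma n}$ independent of $q$.

For each such $p$, the curve $(g^{t,u})_p$ is within $O(\rho^{2m})$ of $X_0$. Hence $\chi(g_p)=1$ for every $g\in X$ within $\rho^{n+2m}$ of $g^{t,u}$. No such $g$ is bad. ∎

## 8 Counting argument

### 8.1 Two projection estimates

We write $\mathcal N(A,\varepsilon)$ for the number of balls of radius $\varepsilon$ needed to cover $A$. Let $\tau$ be a fixed positive integer, and put $\delta=\rho^\tau$. A finite family $(\xi_q)_{q\in S}$ in $[-1,1]$ is **spread** if every interval of length $R\ge\delta$ contains a proportion $\lessapprox R^\gamma$ of it.

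**Lemma 8.1.** *Let $A$ be a finite set of polynomials of degree at most $e\in\{2,3\}$, with $O(1)$ elements in each $\varepsilon$-ball. Let $(\xi_q)$ be spread, and let $A_q\subset A$ satisfy $\sum_q\#A_q\gtrapprox\#A\,\#S$. Then each of the following holds for $\gtrapprox\#S$ indices $q$:*

*(i) $\mathcal N(\{v(\xi_q):v\in A_q\},\varepsilon)\gtrapprox(\#A)^{1/(e+1)}$;*

*(ii) if $e=2$, then $\mathcal N(\{(v(\xi_q),v'(\xi_q)):v\in A_q\},\varepsilon)\gtrapprox(\#A)^{2/3}$.*

*Proof.* There are $\gtrapprox\#S$ indices for which $\#A_q$ is at least half its average. Among them, consider the half with the smallest covering numbers. By Hölder's inequality, the sets $A_q$ of $e+1$ random indices from this half have on average $\gtrapprox\#A$ common elements. Since the family is spread, we can achieve this with points $\xi_q$ at mutual distances $\gtrapprox1$.

By interpolation, one of these $e+1$ indices satisfies (i). For (ii), the three projections have kernels spanned by the polynomials $(\xi-\xi_q)^2$. These form a basis, so the Loomis–Whitney inequality applies. In both cases the bound then holds for every index in the other half. ∎

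The next statement is the rank one case of [He, Theorem 1], and is due to Bourgain [B].

**Theorem 8.2.** *Given $0<\alpha<3$ and $\kappa>0$, there is $\varepsilon>0$ such that the following holds for small $\delta$. Let $A$ be a subset of the unit ball of $\mathbb R^3$, and let $\mu$ be a probability measure on directions. Suppose that $\mathcal N(A,\delta)\ge\delta^{-\alpha+\varepsilon}$, and that for all $R\ge\delta$:*

- *$\mathcal N(A\cap B(z,R),\delta)\le\delta^{-\varepsilon}R^\kappa\mathcal N(A,\delta)$ for every $z$;*
- *the directions within angle $R$ of any given plane have measure at most $\delta^{-\varepsilon}R^\kappa$.*

*Then there is a set of directions of measure at least $1-\delta^\varepsilon$ whose orthogonal projections $\pi$ satisfy $\mathcal N(\pi A',\delta)\ge\delta^{-\alpha/3-\varepsilon}$ for every $A'\subset A$ with $\mathcal N(A',\delta)\ge\delta^\varepsilon\mathcal N(A,\delta)$.*

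A quadratic polynomial of norm 1 has modulus less than $R$ only on two subintervals of $[-1,1]$ of length $O(\sqrt R)$. So for a spread family, the directions $(1,\xi_q,\xi_q^2)$ satisfy the last hypothesis whenever $\kappa\le\gamma/2$.

### 8.2 Jets and cells

Let $\omega$ be a path with final curve $g_\omega$. Let $q$ be its last $w$ blocks, and let $G\in U$ be the curve reached just before them. Let $J_w(\omega)$ be the cubic Taylor polynomial at $0$ of
$$\xi\mapsto\rho^{-w}\big(G(x_q+\rho^w\xi)-y_q\big).$$
Its quadratic coefficient is $O(\rho^w)$, its cubic coefficient is $O(\rho^{2w})$, and the remainder is $O(\rho^{3w})$.

The **$(w,j)$-cell** of $\omega$ consists of $q$ and the dyadic cube of side $\rho^j$ containing $J_w(\omega)$. For a set $\Omega$ of paths, $N(\Omega;w,j)$ denotes the number of its cells.

For two paths with the same last $w$ blocks, (a) gives
$$\|J_w(\omega)-J_w(\tilde\omega)\|+\rho^{3w}=\rho^{o(1)}\big(\|g_\omega-g_{\tilde\omega}\|+\rho^{3w}\big).\tag{8.1}$$
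In particular, $N(\Omega;j,j)\lessapprox N(\Omega;j+1,j+1)$.

**Lemma 8.3.** *Let $j\le3w$, and let the paths of $\Omega$ have length at least $w+c$.*

*(i) If $c\le j-w$, then $N(\Omega;w+c,j)\lessapprox\rho^{-\gamma c}N(\Omega;w,j)$.*

*(ii) If $2c\le j-2w$, then $N(\Omega;w+c,j)\lessapprox N(\Omega;w,j)$.*

*Proof.* A $(w,j)$-cell determines $G(x_q)$ and $G'(x_q)$ up to $O(\rho^j)$. It determines $D_1G(x_q)$ up to $O(\rho^{j-w})$, and $D_2G(x_q)$ up to $O(\rho^{j-2w})$. By (6.2) and (d), there are $\lessapprox\rho^{-\gamma c}$ possibilities for the preceding $c$ blocks in case (i), and $\lessapprox1$ in case (ii). Given these blocks, (8.1) leaves $\lessapprox1$ possible $(w+c,j)$-cells. ∎

### 8.3 The renormalizations of a curve spread out

A set $\Omega$ of paths of length $k$ from a single curve of $U$ is **large** if $\#\Omega\gtrapprox\rho^{-\gamma k}$. The curve may depend on $\rho$, and we allow $\rho$ to run through a subsequence.

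By the upper bound on the number of paths, the prefixes having $\gtrapprox\rho^{-\gamma\tau}$ continuations of length $\tau$ in a large set form a large set. In particular,
$$N(\Omega;w,j)\gtrapprox\rho^{-\gamma w}\quad\text{for large }\Omega.\tag{8.2}$$

Call $\alpha$ **attainable** if, for every sufficiently large $j$, there is $k_0$ such that all large sets of paths of length at least $k_0$ satisfy
$$N(\Omega;j,j)\gtrapprox\rho^{-(\gamma+\alpha)j}.$$

**Proposition 8.4.** *Every $\alpha<3$ is attainable.*

*Proof.* Let $\Omega$ be a large set of sufficiently long paths. Let $w=\tau$ or $w=2\tau$, and put $j=w+\tau$.

Remove the last $\tau$ blocks, and take a large set $\Omega'$ of prefixes, each with $\gtrapprox\delta^{-\gamma}$ continuations in $\Omega$. Put $N_i=N(\Omega';w,i)$. We pigeonhole the number of subcells of each cell, from the finest level to the coarsest. This keeps $\Omega'$ large, and ensures that each $(w,i)$-cell of $\Omega'$ contains $\asymp N_{i'}/N_i$ of its $(w,i')$-cells, for $w\le i\le i'\le w+2\tau$.

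Fix a $(w,w)$-cell $C$ of $\Omega'$, with word $q'$. Choose one prefix in each of its $(w,w+2\tau)$-cells, and let $A$ be the set of their polynomials $J_w$. Let $S$ be the set of their continuations in $\Omega$, and let $A_q\subset A$ correspond to the prefixes continued by $q$. Put
$$\xi_q=\rho^{-w}(x_{q'q}-x_{q'}).$$
By (8.1), the final curves of these prefixes are within $\rho^{\tau-o(1)}$ of each other. By (c), $\#S=\delta^{-\gamma+o(1)}$ and $(\xi_q)$ is spread. Each element of $A$ lies in $\gtrapprox\#S$ of the sets $A_q$.

If a prefix with polynomial $v$ is continued by $q$, the resulting path has
$$J_j(\xi)=\delta^{-1}v(\xi_q+\delta\xi)+\mathrm{const}(q',q)+O(\rho^j).$$
So its $(j,j)$-cell determines $q'$ and $q$, and determines $v(\xi_q),v'(\xi_q),v''(\xi_q)$ up to $O(\rho^{j+\tau}),O(\rho^j),O(\rho^w)$. It therefore also determines $C$, up to $O(1)$ choices.

Let $b(C,q)$ be the number of rectangles of size $\rho^{j+\tau}\times\rho^j$ needed to cover the points $(v(\xi_q),v'(\xi_q))$, $v\in A_q$. We have shown that
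$$N(\Omega;j,j)\gtrapprox\sum_C\sum_{q\in S}b(C,q).\tag{8.3}$$

*Step 1: some $\alpha>0$ is attainable.* Take $w=\tau$ and $c=\lfloor\tau/2\rfloor$. By (8.2) and Lemma 8.3(ii), $N_\tau\gtrapprox\rho^{-\gamma\tau}$ and $N_{3\tau}\gtrapprox\rho^{-\gamma(\tau+c)}$. Lemma 8.1(i) with $e=3$ and (8.3) give
$$N(\Omega;2\tau,2\tau)\gtrapprox N_\tau\,\delta^{-\gamma}(N_{3\tau}/N_\tau)^{1/4}\gtrapprox\rho^{-2\gamma\tau-\gamma c/4}.$$
So $\gamma/20$ is attainable.

*Step 2: the increment.* Suppose that the supremum $\alpha_*$ of the attainable numbers is less than 3. Let $\varepsilon\le\alpha_*$ be given by Theorem 8.2 for $\alpha_*$ and $\kappa=\frac12\min(\alpha_*,\gamma)$. Put $\alpha=\alpha_*-\varepsilon/100$, which is attainable. Take $\tau$ large and $w=2\tau$.

By Lemma 8.3(i),
$$N_i\gtrapprox\rho^{\gamma(i-2\tau)}N(\Omega';i,i)\gtrapprox\delta^{-2\gamma}\rho^{-\alpha i}\qquad(2\tau\le i\le4\tau).\tag{8.4}$$
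Passing to a subsequence, write $N_{k\tau}=\delta^{-2\gamma-e_k+o(1)}$ for $k=2,3,4$. Thus $e_k\ge k\alpha$. The cubic coefficients are now $O(\delta^4)$, so we may treat all polynomials as quadratic.

Consider a cube $Q$ of side $\delta^3$ which meets $A$. By Lemma 8.1(i), there are $\gtrapprox\#S$ indices $q$ for which
$$\mathcal N(\{v(\xi_q):v\in A_q\cap Q\},\delta^4)\gtrapprox\delta^{-\pi},\qquad\text{where }\pi=(e_4-e_3)/3.\tag{8.5}$$
Now apply Lemma 8.1(ii), at scale $\delta^3$, to the centres of the cubes $Q$. Attach to each $q$ the cubes which satisfy (8.5). We obtain $b(C,q)\gtrapprox\delta^{-2(e_3-e_2)/3-\pi}$ for $\gtrapprox\#S$ indices $q$. By (8.3),
$$N(\Omega;3\tau,3\tau)\gtrapprox\delta^{-3\gamma-e},\qquad\text{where }e=\tfrac13e_2+\tfrac23e_3+\pi.\tag{8.6}$$

If $e_3\ge3\alpha+\varepsilon/2$, then $e=(e_2+e_3+e_4)/3\ge3\alpha+\varepsilon/6$.

Otherwise, rescale $A\cap Q$ to unit size. By (8.4), it has $\gtrapprox\delta^{-\alpha+\varepsilon/2}$ elements. For $0\le i\le\tau$, the proportion of them in a ball of radius $\rho^i$ is
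$$O(N_{3\tau}/N_{3\tau+i})\lessapprox\delta^{-\varepsilon/2}\rho^{\alpha i}.$$
Intermediate radii cost a factor $\rho^{-3}$, which is at most $\delta^{-\varepsilon/4}$ for large $\tau$. So Theorem 8.2 applies, and (8.5) holds with $\pi=\alpha_*/3+\varepsilon$. Then (8.6) holds with $e\ge3\alpha+\varepsilon$.

In both cases $e/3\ge\alpha+\varepsilon/18$. Taking $\tau=\lfloor j/3\rfloor$ for an arbitrary large $j$, we find that $\alpha_*+\varepsilon/30$ is attainable. This is a contradiction. ∎

### 8.4 Construction of the recurrent compact set

*Proof of Theorem 4.2.* Take $\alpha=3-\gamma/(8M)$. By Proposition 8.4, we can choose $m$, and then $L\ge2$, so that every large set of paths of length $Ln$ satisfies
$$N(\Omega;2n,2n)\gtrapprox\rho^{-2n(\gamma+3)+\gamma m/4}.\tag{8.7}$$

*Few paths end in the bad set.* Let $b_k(g)$ be the number of paths of length $kn$ from $g$ which end in $\mathcal B$.

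Consider such a path, with $k\ge2$ and last $2n$ blocks $q$. Its polynomial $J_{2n}$ is affine up to $O(\rho^{2n})$. So its $(2n,2n)$-cell corresponds to a set of parameters $(t,u)$ of measure $\gtrapprox\rho^{4n}$ for which $g^{t,u}$ is within $\rho^{n+2m}$ of $\mathcal B$. For fixed $q$, these sets have bounded overlap. By Proposition 7.2, the total number of such cells is
$$\lessapprox\rho^{-2n\sigma-4n+\gamma m/2}=\rho^{-2n(\gamma+3)+\gamma m/2}.$$
By (8.7), the paths of length $Ln$ ending in $\mathcal B$ never form a large set. So there is $c>0$ such that, for small $\rho$,
$$b_L(g)\le\rho^{-\gamma Ln+c}\quad\text{for every }g\in U.\tag{8.8}$$

*Recurrence.* By the definition of $\mathcal B$,
$$T^{k+1}1\ge\Lambda\,(T^k1-b_k)\quad\text{on }X.\tag{8.9}$$
Put $\mu=\Lambda/4$, and define
$$\Phi=T^L1-\sum_{k=0}^{L-1}\mu^{L-k}\,T^k1,\qquad\mathcal K=\{g\in X:\ \Phi(g)\ge0\}.$$
The set $\mathcal K$ is compact. Since $\Lambda\gtrapprox\rho^{-\gamma n}$, (8.8) and (8.9) show that, for small $\rho$,
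$$T\Phi-\mu\Phi=T^{L+1}1-2\mu\,T^L1+\mu^{L+1}\ge\mu^{L+1}-\Lambda b_L>0\quad\text{on }X.$$

So every $g\in\mathcal K$ has some $p\in\mathcal W$ with $\chi(g_p)>0$ and $\Phi(g_p)>0$. Then $g_p$ is interior to $\mathcal K$ in $U$, and by compactness this holds with a uniform margin. Renormalized lines close enough to $X$ belong to $U$. This gives the recurrence property of Definition 4.1.

*An affine map in $\mathcal K$.* Let $0\le k<L$ and $q\in\mathcal P^{kn}$. By Proposition 7.2, the affine maps $\ell$ with $\ell_q\in\mathcal B$ have measure $\lessapprox\rho^{kn+\gamma m/2}$. Summing over $q$ gives
$$\int b_k(\ell)\,d\ell\lessapprox\rho^{-\gamma kn+\gamma m/2}.$$
The affine maps in $X$ have measure $\gtrapprox1$. So one of them satisfies $b_k(\ell)\le\rho^{-\gamma kn+\gamma m/4}$ for all $k<L$.

By (8.9) and induction, $T^{k+1}1(\ell)\ge2\mu\,T^k1(\ell)$ for all $k<L$. Therefore
$$\Phi(\ell)\ge\Big(1-\sum_{k<L}2^{k-L}\Big)T^L1(\ell)>0,$$
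and $\ell\in\mathcal K$. ∎
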